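\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Stationary shocks in the incompressible Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct stationary solutions to the incompressible Euler system that are bounded, smooth away from a hyperplane, and dissipate energy on that hyperplane, as a shock does. They belong to the Onsager-critical space $B^{1/3}_{3,\infty}$. On the torus they are driven by a smooth force which does positive work, and on the whole space no force is needed. The dimension of the singular set is optimal: a stationary solution in the critical space that is $C^1$ outside a closed set of codimension greater than one has no anomalous flux. In the plane the density of dissipation can be any smooth periodic function, and two nearly uniform streams that carry the same mass and momentum can be joined whatever energy they carry. The solutions consist of infinitely many rows of small vortex pairs in exact equilibrium. Convex integration is not used.
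\end{abstract}

\maketitle

\section{Introduction}
We consider weak solutions to the stationary Euler system
\begin{equation}\label{e:ES}
\begin{split}
\diver (V\otimes V) + \nabla P &= F\\
\diver V &= 0
\end{split}
\end{equation}
on $\T^n=\R^n/\Z^n$ or on $\R^n$, $n\geq 2$. Here $V\in L^3_{\rm loc}$ is the velocity, $P\in L^{3/2}_{\rm loc}$ is the pressure, and the force $F$ is always smooth. In terms of the Bernoulli function $H=|V|^2+2P$, the anomalous dissipation of Duchon and Robert \cite{DR} is the distribution
\begin{equation}\label{e:D}
D = F\cdot V-\tfrac12\diver (HV).
\end{equation}
On the torus its integral is the work of the force, $\Pi=\int F\cdot V$. It is known that $D=0$ if $\|V(\cdot+h)-V\|_3=o(|h|^{1/3})$, see \cite{CET,DR,CCFS}. Our subject is the Onsager-critical class $B^{1/3}_{3,\infty}$, where $o$ is replaced by $O$.

Three lines of work lead to this class. The first is Onsager's conjecture \cite{onsager}. Convex integration gives time dependent solutions that do not conserve energy at every exponent below $\frac13$, see \cite{isett,isett-end,NV,GR,GKN}, and it gives stationary solutions of much lower regularity, \cite{ChSz,EPP}. These constructions stop short of the critical space; see \cite{drivas} for a survey. The critical fields with non-zero flux found in \cite{eyink,CCFS} do not solve the equation with a smooth force, and the borderline examples of \cite{CP} also require a rough force.

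The second is the search for a stationary example with a simple singular set. Luo and Shvydkoy \cite{LS} in 2D, and Shvydkoy \cite{shv} in 3D, examined homogeneous solutions of the critical degree. After truncation such a solution would lie in $B^{1/3}_{3,\infty}$, be smooth away from one point, and solve \eqref{e:ES} with a smooth force. They asked whether $\Pi\neq0$ is possible and found that in this class it is not. In \cite{shv} this is taken as a sign that the Euler system may not allow dissipation with extreme intermittency.

The third is the analogy with compressible shocks, which are exactly Onsager-critical and do dissipate. For incompressible flows the results have been negative. Regular vortex sheets conserve energy by Shvydkoy \cite{shv-sing}, and so do solutions in $BV\cap L^\infty$ by De Rosa and Inversi \cite{DI}. De Rosa, Inversi and Nesi \cite{DIN} proved that a bounded solution does not dissipate on hypersurfaces if its velocity and pressure have strong one-sided traces.

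In this paper we show that stationary incompressible shocks exist. For every $n\geq2$ we construct a solution of \eqref{e:ES} on $\T^n$ which is smooth away from a coordinate hyperplane $S$ and satisfies
\begin{equation}\label{e:main}
|\nabla^m V|+|\nabla^m P|\leq C_m \dist(\cdot,S)^{-m}\quad (m\geq0),\qquad D=\cH^{n-1}|_S .
\end{equation}
The force is smooth and vanishes near $S$. In particular $V\in L^\infty\cap B^{1/3}_{3,\infty}$, $D\geq0$, and $\Pi=1$. The constant density of $D$ can be replaced by any smooth periodic function of one variable, Theorem~\ref{t:main}. On $\R^n$ there is a solution of the form \eqref{e:main} with $F=0$ which is a uniform stream on one side of $S$, Corollary~\ref{c:entire}. Conversely, $D=0$ for every solution in $B^{1/3}_{3,\infty}$ that is $C^1$ outside a closed set of Hausdorff dimension less than $n-1$, Theorem~\ref{t:sharp}. Thus the flux anomaly sought in \cite{shv} does occur on the torus, and the least dimension of a singular set that supports it is exactly $n-1$. The construction also gives a gluing theorem. Two planar flows close to a uniform stream can be joined across a slab, at critical regularity and without force, as soon as they carry the same mass and momentum, Theorem~\ref{t:glue}.

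The flows are planar. A stream crosses the line $y=0$ and passes through rows of small vortex pairs placed at the heights $2^{-k}$. Each pair swims against the stream and stays at rest. Off the vortex cores the flow is potential, so $H$ is constant there. The rows exert forces on their neighbors, and in equilibrium they transmit a stress from scale to scale. At $y=0$ this stress is balanced by a jump of $H$. Sections~\ref{s:pair} and \ref{s:row} treat one pair and one row. In Section~\ref{s:cascade} we put all rows in equilibrium at once by a fixed point argument.

We make no claim that these solutions are vanishing viscosity limits. We also do not localize them to compactly supported flows in $\R^3$, although we expect this to be possible.

\section{Equations in complex form and vortex pairs}\label{s:pair}
We identify $(x,y)$ with $z=x+iy$ and encode a planar field by $Z=V_2+iV_1$. Then $2\partial_{\bar z}Z=\omega+i\diver V$, where $\omega$ is the vorticity. A compactly supported vorticity induces the velocity $\frac1{2\pi}\int\frac{\omega(z')}{z-z'}\,dA(z')$. If $V=(-\psi_y,\psi_x)$, then $Z=2\partial_z\psi$ and the unforced system reads
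\begin{equation}\label{e:H}
\nabla H=2\omega\nabla\psi .
\end{equation}
The fluxes of mass, momentum and energy through a horizontal line are, respectively,
\begin{equation}\label{e:flux}
U=\re Z,\qquad \tau=V_2^2+P+iV_1V_2=\tfrac12(H+Z^2),\qquad \tfrac12 HU .
\end{equation}
Two bounded solutions on opposite sides of a horizontal line form a weak solution if the weak limits of $U$ and $\tau$ agree along some sequences of parallel lines approaching it. This follows by integrating by parts outside a thin strip. When $Z$ oscillates, the weak limit of $Z^2$ is not determined by that of $Z$, and this leaves room for the energy flux to jump.

Two point vortices with circulations $\pm2\pi$ at $z=\pm\frac12$ are at rest in the stream $Z=1$. We need a smooth version of this pair which adapts to a nearly uniform ambient flow. Desingularization of point vortices is a classical subject, see \cite{SV,LWZ}, and the next lemma is a variant of it.

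\begin{lemma}\label{l:pair}
Let $\e>0$ be small. To each holomorphic $Z_0$ in the unit disc with $|Z_0-1|\leq\e$ one can assign a real smooth function $\Omega=\Omega[Z_0]$, supported in $\{|z|\leq\frac34\}$, so that:
\begin{itemize}
\item[(i)] $\int\Omega=0$, $\int|\Omega|=4\pi$, and $\frac1{2\pi}\int z\,\Omega=1+O(\e)$;
\item[(ii)] $Z_0\mapsto\Omega$ is continuous from $L^\infty$ to $L^1$, and $\|\Omega\|_{C^m}\leq C_{m,\e}$;
\item[(iii)] if $\int\Omega Z_0=0$, then the sum of $Z_0$ and the velocity induced by $\Omega$ solves the unforced Euler system in the disc, with $H$ equal to a single constant off the support of $\Omega$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a smooth radial non-increasing $\omega_0\geq0$ which is constant for $r\leq0.9$, is positive exactly for $r<1$, and has integral $2\pi$. Let $G\omega=\frac1{2\pi}\log|\cdot|*\omega$ and $\psi_0=G\omega_0$. Then $\psi_0'>0$ for $r>0$, and $\psi_0=\log r$ for $r\geq1$. Hence $\omega_0=\Gamma(\psi_0)$ for a smooth non-increasing $\Gamma\geq0$ which vanishes exactly on $[0,\infty)$. We look for
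\[
\Omega(z)=\e^{-2}\omega_+\Big(\frac{z-z_0}{\e}\Big)-\e^{-2}\omega_-\Big(\frac{z+z_0}{\e}\Big),
\]
with $\omega_\pm$ continuous on $\{|v|\leq2\}$ and extended by zero. At the point $\pm z_0+\e v$, the ambient flow and the other core produce the velocity
\[
Z_\pm(v)=Z_0(\pm z_0+\e v)-\frac1{2\pi}\int\frac{\omega_\mp(v')\,dA(v')}{2z_0\pm\e(v-v')} .
\]
Put $g_\pm(v)=\pm\e\re\int_0^vZ_\pm$. Up to a constant, $\pm\psi(\pm z_0+\e v)=G\omega_\pm+g_\pm$. Consider the system
\begin{equation}\label{e:core}
\begin{gathered}
\omega_\pm=\Gamma(G\omega_\pm+g_\pm+\alpha_\pm),\qquad \int\omega_\pm=2\pi,\qquad \int v\,\omega_\pm=0,\\
\int\omega_+Z_++\int\omega_-Z_-=0
\end{gathered}
\end{equation}
for $\omega_\pm$, real affine functions $\alpha_\pm$, and $z_0\in\mathbb C$. It is $C^1$ in the unknowns and in the parameters $(\e,Z_0)$. For $\e=0$, $Z_0=1$ it has the solution $\omega_\pm=\omega_0$, $\alpha_\pm=0$, $z_0=\frac12$.

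We claim that the linearization at this point is invertible. For $\e=0$ the first line of \eqref{e:core} involves neither $z_0$ nor the other core, and given the first line the second reads $4\pi(1-\frac1{2z_0})=0$. So it suffices to invert
\[
(\omega,\alpha)\mapsto\Big(\omega+Q(G\omega+\alpha),\ \int\omega,\ \int v\,\omega\Big),\qquad Q=-\Gamma'(\psi_0)=-\omega_0'/\psi_0'\geq0 .
\]
This operator is Fredholm of index zero. For an element of its kernel, $\phi=G\omega+\alpha$ solves $\Delta\phi+Q\phi=0$ in the plane, and $\omega=-Q\phi$. We examine the angular modes $\phi_m(r)$.

If $\phi_0\not\equiv0$, normalize it to be $1$ for $r\leq0.9$. On $[0.9,1]$ we have $r\psi_0'\geq\frac12(0.9)^2\omega_0(0)$, so $\int Qr\,dr\leq2(0.9)^{-2}$. Hence $-3\leq\phi_0'\leq0$ as long as $\phi_0\geq0$, and $\phi_0\geq0.7$ on $[0,1]$. This contradicts $\int Q\phi=0$. For $|m|=1$ the regular solutions are multiples of $\psi_0'$, and they are excluded by $\int v\,\omega=0$. For $|m|\geq2$ the ratio $w=\phi_m/\psi_0'$ vanishes at $0$ and at $\infty$ and solves $(r\psi_0'^2w')'=(m^2-1)r^{-1}\psi_0'^2w$. So $w=0$ by the maximum principle. This proves the claim.

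The implicit function theorem now solves \eqref{e:core}, with $z_0=\frac12+O(\e)$. The argument of $\Gamma$ is uniformly close to $\psi_0$, so $\omega_\pm=0$ for $|v|\geq\frac32$. Elliptic regularity bounds all derivatives of $\omega_\pm$. This gives (i) and (ii).

The mutual terms cancel in $\int\omega_+Z_+-\int\omega_-Z_-=\int\Omega Z_0$. So under the hypothesis of (iii) both $\int\omega_\pm Z_\pm$ vanish, that is, $\int\omega_\pm\nabla g_\pm=0$. Also $\int\omega_\pm\nabla G\omega_\pm=0$ by antisymmetry. By \eqref{e:core}, $\omega_\pm\nabla(G\omega_\pm+g_\pm+\alpha_\pm)$ is the gradient of a function that vanishes wherever $\omega_\pm$ does. Integrating it we find $\nabla\alpha_\pm=0$, and then the same fact gives \eqref{e:H}.
\end{proof}

\section{A row of vortex pairs}\label{s:row}
From now on periodic means $1$-periodic in $x$. Let $L$ be a large power of $2$, and set
\begin{equation}\label{e:par}
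\theta=2^{-J}=L^{-6},\qquad a=L^{-17},\qquad \e=L^{-30}=(aL^2)^2 .
\end{equation}
In this section and the next, constants implied in $\lesssim$ and $O(\cdot)$ are absolute. For $k\in\Z$ put
\[
y_k=2^{-k},\quad \lambda_k=2\pi2^k,\quad \ell_k=\frac{y_k}{L},\quad \sigma_k=\frac{y_k}{|y-y_k|},\quad S_k=\{\tfrac58y_k<y<\tfrac{13}8y_k\}.
\]
Let $\chi$ be the even piecewise linear function equal to $1$ on $[-1,1]$ and to $0$ off $[-2,2]$. We write $P_m$ for the Fourier multiplier $\chi(\xi/\lambda_m)$, and $\Delta_m=P_m-P_{m-1}$. Conventions for multipliers and the standard estimates (A1)--(A4) are collected in the Appendix.

\subsection{Construction of a row}
Fix $k\geq0$ and write $\ell=\ell_k$, $t=\ell\xi$. Let $p_j=j\ell+iy_k$ and $B_j=\{|z-p_j|<\ell/4\}$, $j\in\Z$. A row is determined by the following periodic data:
\begin{itemize}
\item a trigonometric polynomial $d$ with spectrum in $[-2\lambda_k,-\lambda_k/8]$ and $|d|\leq5a$ on $\R$;
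\item complex numbers $\eta_j$ with $|\eta_j|\leq aL^{3/2}$;
\item holomorphic functions $w_j$ on $B_j$ with $|w_j|\leq L$.
\end{itemize}
Here $d$ is the wave the row is meant to send downward, $\eta_j$ is an extra displacement of the $j$-th pair, and $1+\e^2w_j$ is the ambient flow to which that pair is adapted.

Let $d^*(z)=\overline{d(\bar z+2iy_k)}$ be the mirror image of $d$ in the row. Let $d^\#$ be equal to $d$ below the row and to $d^*$ above it. Define trigonometric polynomials by the multipliers
\begin{equation}\label{e:mult}
\rho=-\frac1{2\pi|t|}(d+d^*),\qquad \mu=\frac{3(2\pi-|t|)}{2\pi+|t|}\,\rho,\qquad \zeta^0=\frac{4(\pi-|t|)}{it(2\pi+|t|)}\,\rho .
\end{equation}
With $\Lambda(t)=\frac14t^2(2\pi-|t|)^2$ one checks that
\begin{equation}\label{e:lin}
\mu-\ell\,\partial_z\zeta^0=\rho,\qquad \Lambda\zeta^0+\tfrac i3\Lambda'\mu=0 .
\end{equation}
Put $\mu_j=\mu(p_j)$, which is real, and $\zeta_j=\zeta^0(p_j)+\eta_j$. Since $|t|\sim1/L$ on the spectrum of $\rho$, (A1) and (A2) give $|\mu|+|\zeta^0|\lesssim aL^2$ in $S_k$. So $|\mu_j|+|\zeta_j|\lesssim\sqrt\e$.

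The $j$-th pair has center $z_j=p_j+\ell\zeta_j$, size $\delta_j=\e\ell\sqrt{1+\mu_j}$, and vorticity
\[
\omega_j(z)=\frac1{\delta_j}\Omega_j\Big(\frac{z-z_j}{\delta_j}\Big),\qquad \Omega_j=\Omega[1+\e^2w_j(z_j+\delta_j\,\cdot)] .
\]
Let $T_jg=\frac1{2\pi\e^2}\int\omega_jg\,dA$. By Lemma~\ref{l:pair}(i), Taylor's formula and Cauchy's estimates, for $g$ holomorphic in $B_j$ we have
\begin{equation}\label{e:T}
T_jg=\ell^2(1+\mu_j)g'(p_j)+\ell^3\zeta_jg''(p_j)+O\big(\e\ell^2\sup_{B_j}|g'|\big).
\end{equation}
The pair induces the velocity $\e^2\phi_j$ and the row induces $\e^2f_k$, where
\[
\phi_j(z)=T_j\frac1{z-\cdot},\qquad f_k=\sum_{j\in\Z}\phi_j .
\]
The series converges since $|\phi_j|\lesssim\ell^2|z-p_j|^{-2}$ for $|z-p_j|\geq\ell/2$.

\begin{lemma}\label{l:field}
For $|y-y_k|\geq y_k/8$ we have
\[
|f_k-d^\#|\lesssim aL^{-1/2}\sigma_k,\qquad |f_k|\lesssim a\sigma_k^2+\e\sigma_k,\qquad |d^\#|\lesssim\sigma_k^2\sup_\R|d| .
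\]
\end{lemma}
\begin{proof}
By the maximum principle $d^\#$ decays like $e^{-\lambda_k|y-y_k|/8}$, which gives the last bound. By \eqref{e:T},
\[
f_k(z)=\ell\sum_jg(p_j)+O(aL^{-1/2}\sigma_k^2+\e\sigma_k),\qquad g(p)=\frac{\ell(1+\mu(p))}{(z-p)^2}+\frac{2\ell^2\zeta^0(p)}{(z-p)^3},
\]
where the first error term comes from $\eta$. By (A4), in the strip of half-width $y_k/16$, the sum can be replaced by the integral over $\im p=y_k$ at the cost of $O(e^{-\pi L/8}\sigma_k)$. Integrating by parts and using \eqref{e:lin}, this integral is $\ell\int(1+\rho(p))(z-p)^{-2}dp$. By residues, $\int e^{i\xi p}(z-p)^{-2}dp$ equals $-2\pi|\xi|e^{i\xi z}$ if $\xi(y-y_k)>0$ and vanishes otherwise. So the integral is $d^\#(z)$, and the first two bounds follow.
\end{proof}

\subsection{Forces on a row}
Place the row in an exterior flow $1+\e^2A$, where $A$ is periodic and holomorphic in $S_k$ and satisfies there
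\begin{equation}\label{e:A}
|A|\lesssim a,\qquad |P_mA|\lesssim a4^{m-k}+\e\quad(m\leq k).
\end{equation}
The force on the $j$-th pair is proportional to
\[
\Phi_j=\ell^{-1}T_j(f_k-\phi_j+A).
\]
Let $N=\Phi-\Lambda\eta$. Let $\Sigma^+$ and $\Sigma^-$ be the holomorphic functions $(f_k+A)^2$ near the lines $y=\frac32y_k$ and $y=\frac34y_k$. We define a formal Fourier series $R$ by
\begin{equation}\label{e:R}
\hat R(\xi)=\hat\Sigma^+(\xi)-\hat\Sigma^-(\xi)+4\pi i\,\hat N(\xi).
\end{equation}
The next lemma has two parts. The row absorbs the short waves of its load by a small displacement. The long waves of the load are, up to a small error, the difference of the stresses on its two sides.

\begin{lemma}\label{l:force}
We have
\begin{gather}
|\Lambda^{-1}(1-P_{k-J-2})N|\lesssim aL,\label{e:high}\\
|P_mR|\lesssim2^{m-k}a\theta^2\ \text{ on }\R,\quad\text{for } m\leq k-J.\label{e:low}
\end{gather}
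In particular, letting $m\to-\infty$, $\hat R(0)=0$.
\end{lemma}
\begin{proof}
Applying \eqref{e:T} twice we find, for $l\neq j$,
\[
\ell^{-1}T_j\phi_l=-\frac{2(1+\mu_j+\mu_l)}{(j-l)^3}+\frac{6(\zeta_j-\zeta_l)}{(j-l)^4}+c_{jl},\qquad |c_{jl}|\lesssim\frac\e{|j-l|^3}.
\]
The left side is antisymmetric in $j,l$ by Fubini's theorem, hence so is $c_{jl}$. For $|t|\leq\pi$ we have $6\sum_{l\neq0}(1-e^{-ilt})l^{-4}=\Lambda(t)$, and therefore $-2\sum_{l\neq0}e^{-ilt}l^{-3}=\frac i3\Lambda'(t)$. So the explicit terms add up to $\Lambda\zeta+\frac i3\Lambda'\mu$, which is $\Lambda\eta$ by \eqref{e:lin}. Thus
\begin{equation}\label{e:N}
N_j=\sum_{l\neq j}c_{jl}+\ell^{-1}T_jA=\ell A'(p_j)+O(\e).
\end{equation}

Define $M$ by $\ell\lambda_M=\pi/4$. By (A3) we may replace $A'$ by $P_MA'$ on the right of \eqref{e:N}. The symbol of $\Lambda^{-1}(1-P_{k-J-2})$ is supported in $|t|\gtrsim\theta/L$, and by (A1) its norm is $\lesssim(L/\theta)^2$. So the term $O(\e)$ contributes $O(\e L^{14})=O(aL)$. By (A1) and \eqref{e:A}, the main term contributes at most a constant times
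\[
\sum_{m=k-J-1}^M\frac{\sup_{y=y_k}|\Delta_mA|}{\ell\lambda_m}\lesssim L\sum_{m=k-J-1}^k2^{k-m}(a4^{m-k}+\e)+L\sum_{m>k}2^{k-m}a\lesssim aL .
\]
This proves \eqref{e:high}.

Fix $x_0\in\R$ and let $\varphi(z)=\sum_\xi\chi(\xi/\lambda_m)e^{i\xi(x_0-z)}$. By (A1) and (A2), on each line with $|y|\leq2y_m$ we have $\|\varphi\|_1\lesssim1$ and $\|\varphi'\|_1\lesssim\lambda_m$. Below, integrals and sums over $j$ are taken over one period, and $\int_+$, $\int_-$ refer to the lines $y=\frac32y_k$, $y=\frac34y_k$. Since $f_k=\sum_jT_j\,\pi\cot\pi(z-\cdot)$, the residue theorem gives $(\int_+-\int_-)f_kA\varphi=-2\pi i\sum_jT_j(A\varphi)$. Also $(\int_+-\int_-)A^2\varphi=0$. Hence
\[
P_mR(x_0)=\Big(\int_+-\int_-\Big)f_k^2\varphi+4\pi i\,\ell\sum_j\sum_{l\neq j}c_{jl}\varphi(p_j)-4\pi i\sum_jT_j\big(A(\varphi-\varphi(p_j))\big).
\]
In the first term move the lines to $y=\pm2y_m$. By Lemma~\ref{l:field} it is $O(a^24^{m-k})$. In the second term antisymmetry lets us replace $\varphi(p_j)$ by $\frac12(\varphi(p_j)-\varphi(p_l))$. Since $\sum_j|\varphi(p_j)-\varphi(p_{j-l})|\leq|l|\,\|\varphi'\|_1$, this term is $O(\e\ell\lambda_m)$.

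For the third term, the mean value inequality gives $\ell\sum_j\sup_{B_j}|\varphi'|\lesssim\lambda_m$. So by \eqref{e:T} and (A4) the last sum equals
\[
\ell^2\sum_jA(p_j)\varphi'(p_j)+O(\e\ell\lambda_m)=\ell\int_{y=y_k}(P_{m+1}A)\,\varphi'\,dx+O(\e\ell\lambda_m).
\]
By \eqref{e:A} this is $O((a\theta^2+\e)\ell\lambda_m)$. As $a^2\leq\e\leq a\theta^2$ and $\ell\lambda_m\lesssim2^{m-k}$, we obtain \eqref{e:low}.
\end{proof}

\section{The cascade}\label{s:cascade}
We now place a row at each height $y_k$, $k\geq0$, and attach the index $k$ to the objects of Section~\ref{s:row}. We call a triple $(h,\gamma,s)$ of periodic functions \emph{admissible} if $h$ is holomorphic in $0<y<2$, the functions $\gamma,s$ are defined on $\R$, $\gamma$ has only negative frequencies, and
\[
|h|,\ |\gamma|,\ |s|\leq a^2 .
\]
Our goal is an equilibrium $Z=1+\e^2f$, $f=h+\sum f_k$, such that $f-h$ and $f^2$ have the weak boundary values $\gamma$ and $s$ on $y=0$.

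\subsection{Screening}
Each row sends down a field of size $a$. These fields add up to a bounded one only if the lower rows cancel what the upper rows send. We build this cancellation into the definition of the exterior flow.

Let $g_j$, $j\geq0$, be periodic and holomorphic for $|y-y_j|>y_j/8$. Denote by $g_j^+$, $g_j^-$ the restrictions to the upper and the lower half-plane. The trigonometric polynomials $P_mg_j^\pm$ are defined everywhere. In $S_k$ put
\[
\cA_k[g]=\sum_{j>k}g_j^++(1-P_k)\sum_{j<k}g_j^--\sum_{j\geq k}P_kg_j^-,
\]
so that
\begin{equation}\label{e:screen}
g_k+\cA_k[g]=\sum_jg_j-P_k\sum_jg_j^- .
\end{equation}

\begin{lemma}\label{l:screen}
Suppose that $|g_j|\leq c_2\sigma_j^2+c_1\sigma_j$ for all $j$. Then in $S_k$
\[
|\cA_k[g]|\lesssim c_1+c_2,\qquad |P_m\cA_k[g]|\lesssim c_24^{m-k}+c_1\quad(m\leq k),
\]
and $|\Delta_k\sum_jg_j^-|\lesssim c_1+c_2$ on $\R$.
\end{lemma}
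\begin{proof}
For $j>k$ we have $\sigma_j\lesssim2^{k-j}$ in $S_k$. For $j<k$, (A3) bounds $(1-P_k)g_j^-$ in $S_k$, and $\Delta_kg_j^-$ on $\R$, by $O((c_1+c_2)2^{j-k})$. For $j\geq m$, estimating on the lines $y=\pm2y_m$ and using (A2) we get
\[
|P_mg_j^\pm|\lesssim c_24^{m-j}+c_12^{m-j}\qquad\text{for }|y|\leq2y_m .
\]
It remains to sum over $j$, noting that $P_m(1-P_k)=0$ for $m<k$.
\end{proof}

\subsection{The fixed point map}
The unknown is $X=(\beta_k,r_k,\eta_k,w_k)_{k\geq0}$. Here $\eta_k$ and $w_k$ are as in Section~\ref{s:row}, and $\beta_k$, $r_k$ are trigonometric polynomials such that
\begin{itemize}
\item $\beta_k$ has spectrum in $[-2\theta\lambda_k,2\theta\lambda_k]$, and $|\beta_k|\leq1$ on $\R$;
\item $r_k$ has spectrum in $[-2\lambda_k,-\lambda_k/2]$, and $|r_k|\leq aL^{-1/4}$ on $\R$.
\end{itemize}
Give the set $\cK$ of all such $X$ the product topology, with locally uniform convergence for each $w_{k,j}$. By Montel's theorem it is a compact convex subset of a Fr\'echet space.

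Let $u_k=ae^{-i\lambda_kz}$. The $k$-th row is built from $\eta_k$, $w_k$ and
\begin{equation}\label{e:d}
d_k=d_k^0+r_k,\qquad d_k^0=u_k-\beta_{k-1}u_{k-1}-(1-\beta_{k-2})u_{k-2}.
\end{equation}
Here and below, terms with a negative index are omitted. So the wave $u_k$ is emitted by row $k$ and cancelled by the next two rows, and $\sum_kd_k^0=0$ for $y<0$. The share $\beta_k$ cancelled by row $k+1$ will control the stress between rows $k$ and $k+1$.

For the exterior flow of the $k$-th row we take
\begin{equation}\label{e:Ak}
A_k=h+P_k\gamma+\cA_k[(f_j)_{j\geq0}].
\end{equation}
It satisfies \eqref{e:A} by Lemmas~\ref{l:field} and \ref{l:screen} and by (A2). So $N_k$, $\Sigma_k^\pm$, $R_k$ are defined and Lemma~\ref{l:force} applies. Let
\[
\Theta_k=\Sigma_k^--\sum_{j>k}R_j,
\]
a formal Fourier series whose coefficients converge by \eqref{e:low}. With $q=e^\pi$ we define $X\mapsto X'$ by
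\begin{subequations}\label{e:map}
\begin{align}
w_{k,j}'&=(f_k-\phi_{k,j}+A_k)|_{B_{k,j}},\label{e:map1}\\
r_k'&=\Delta_k\Big(\gamma-\sum_j(f_j^--d_j)\Big),\label{e:map2}\\
\eta_k'&=-\Lambda^{-1}(1-P_{k-J-2})N_k,\label{e:map3}\\
\overline{\beta_k'}&=P_{k-J}\Big(\overline{\beta_k}+\frac{\Theta_k-s}{2a^2q(q-1)}\Big)\quad\text{on }\R.\label{e:map4}
\end{align}
\end{subequations}

\begin{proposition}\label{p:map}
If $L$ is large enough, then for all admissible data \eqref{e:map} maps $\cK$ into itself. The image $X'$ depends continuously on $X$ and on the data, taken with the uniform norm.
\end{proposition}
\begin{proof}
The spectral conditions are clear. We have $|w'|\lesssim1$. Lemmas~\ref{l:field} and \ref{l:screen} give $|r_k'|\lesssim aL^{-1/2}$, and \eqref{e:high} gives $|\eta_k'|\lesssim aL$. For large $L$ these are within the required bounds.

To estimate $\beta_k'$ we compute the stress. Apply Lemma~\ref{l:screen} to $f_j-(d_j^0)^\#=O(aL^{-1/4}\sigma_j)$, and apply \eqref{e:screen} to $(d_j^0)^\#$. On the line $y=\frac34y_k$ this gives
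\[
f_k+A_k=u_k+(1-\beta_{k-1})u_{k-1}+\sum_{j>k}(d_j^0)^*+O(aL^{-1/4}),
\]
where each mirror image is taken in its own row. The explicit part is $O(a)$. It is a sum of waves $e^{\pm i\lambda_jz}$, $j\geq k-1$, whose amplitudes have spectrum in $|\xi|\leq2\theta\lambda_j$. When we square it and apply $P_{k-J}$, only products of opposite waves survive.

The mirror image of $u_k$ in row $j$ is $ae^{2\lambda_ky_j}e^{i\lambda_kz}$, and $e^{2\lambda_ky_{k+1}}=q^2$, $e^{2\lambda_ky_{k+2}}=q$. On $\R$ the corresponding mirror images of $\beta_k$ are $\overline{\beta_k}+O(\theta)$, by (A2). So on $\R$, up to $O(a\theta)$, the amplitudes of $e^{i\lambda_kz}$ and $e^{i\lambda_{k-1}z}$ are
\[
-a\big(q^2\overline{\beta_k}+q(1-\overline{\beta_k})\big)\qquad\text{and}\qquad-aq(1-\overline{\beta_{k-1}}).
\]
Using (A2) to carry the error to the real line, we obtain there
\[
P_{k-J}\Sigma_k^-=-2a^2q\,P_{k-J}\Big((q-1)\overline{\beta_k}+1+|1-\beta_{k-1}|^2\Big)+O(a^2L^{-1/4}).
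\]
By \eqref{e:low}, $\sum_{j>k}|P_{k-J}R_j|\lesssim a\theta^3=a^2/L$. Therefore $\overline{\beta_k}$ cancels in \eqref{e:map4}. Since $P_{k-J}$ has norm at most $3$ and $q>23$,
\[
|\beta_k'|\leq3\Big(\frac5{q-1}+\frac1{2q(q-1)}\Big)+O(L^{-1/4})<0.7+O(L^{-1/4})\leq1 .
\]

By Lemma~\ref{l:pair}(ii), each $\omega_{k,j}\in L^1$ depends continuously on finitely many components of $X$. The estimates above show that all series in \eqref{e:map} converge uniformly with respect to $X$ and the data. Continuity follows.
\end{proof}

We fix such an $L$. By Schauder's theorem the map has a fixed point.

\begin{proposition}\label{p:cascade}
Let $X$ be a fixed point, $f=h+\sum_kf_k$, and $H_0\in\R$. Then $Z=1+\e^2f$ is a smooth solution of the unforced Euler system in $0<y<\frac78$, with $H=H_0$ off the supports of the $\omega_{k,j}$, and
\begin{equation}\label{e:der}
|\nabla^mV|+|\nabla^mP|\leq C_my^{-m},\qquad m\geq0 .
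\end{equation}
Along the lines $y=\frac34y_k$, $k\to\infty$, we have $f-h\wto\gamma$ and $f^2\wto s$, weakly$^*$ in $L^\infty(\T)$. If in addition
\begin{equation}\label{e:top}
\int_{y=3/2}f^2\,dx=\int_\T s\,dx,
\end{equation}
then $Z$ is a solution in all of $0<y<2$.
\end{proposition}
\begin{proof}
Sum \eqref{e:map2} over $k$. Since $\sum d_k=\sum r_k$, we see that $\sum f_j^-$ and $\gamma$ have the same Fourier coefficients. By \eqref{e:screen} and \eqref{e:Ak},
\begin{equation}\label{e:true}
f=f_k+A_k\quad\text{in }S_k .
\end{equation}
In particular $\Sigma_k^+=\Sigma_{k-1}^-$ for $k\geq1$. Also, by \eqref{e:map1}, $1+\e^2w_{k,j}$ is the true ambient flow of the pair $(k,j)$.

Equation \eqref{e:map4} gives
\begin{equation}\label{e:stress}
\hat\Theta_k(\xi)=\hat s(\xi)\qquad\text{for }|\xi|\leq\lambda_{k-J}.
\end{equation}
For $k\geq1$, \eqref{e:R} shows that $4\pi i\hat N_k=\hat\Theta_k-\hat\Theta_{k-1}$. So $\hat N_k(\xi)=0$ for $|\xi|\leq\lambda_{k-J-1}$. By \eqref{e:map3},
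\[
\Phi_k=\Lambda\eta_k+N_k=P_{k-J-2}N_k=0 .
\]
For $k=0$, \eqref{e:map3} shows in the same way that $\Phi_0$ is the constant $\hat N_0(0)$. Since all $\hat R_j(0)$ vanish, $4\pi i\hat N_0(0)=\hat s(0)-\hat\Sigma_0^+(0)$, which is zero under \eqref{e:top}.

The equation $\Phi_{k,j}=0$ is the hypothesis of Lemma~\ref{l:pair}(iii) for the pair $(k,j)$. Away from the pairs $Z$ is holomorphic. So \eqref{e:H} holds in the stated region. The bounds \eqref{e:der} follow from \eqref{e:true}, Cauchy's estimates and Lemma~\ref{l:pair}(ii), since all pairs of row $k$ have size comparable to $\e\ell_k$.

The functions $f$ and $f^2$ are bounded, so it suffices to find the limits of their Fourier coefficients. Between rows $k$ and $k+1$ we have $f-h=\sum_{j\leq k}f_j^-+\sum_{j>k}f_j^+$. The coefficients of the first sum tend to those of $\gamma$, and those of the second tend to zero by Lemma~\ref{l:field}. For fixed $\xi$ and large $k$, \eqref{e:stress} gives $\hat\Sigma_k^-(\xi)=\hat s(\xi)+\sum_{j>k}\hat R_j(\xi)$, which tends to $\hat s(\xi)$ by \eqref{e:low}.
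\end{proof}

\section{Gluing of stationary flows}\label{s:glue}
A smooth periodic unforced flow carries the same mass, momentum and energy through every horizontal line. Two cascades placed back to back show that at critical regularity the third constraint disappears.

\begin{theorem}\label{t:glue}
There are constants $Y,\kappa>0$ with the following property. Let two smooth periodic solutions of the unforced Euler system be given in $\{-1<y\leq0\}$ and $\{Y\leq y<Y+1\}$. Suppose that their fluxes $U_1,\tau_1$ through $y=0$ and $U_2,\tau_2$ through $y=Y$ satisfy
\[
\int_\T U_1=\int_\T U_2=1,\qquad \int_\T\tau_1=\int_\T\tau_2,\qquad \|U_\nu-1\|_{C^1}+\|\tau_\nu-1\|_\infty\leq\kappa .
\]
Then both are restrictions of one periodic unforced weak solution which is smooth in $0<y<Y$ and satisfies there $|\nabla^mV|+|\nabla^mP|\leq C_m\min(y,Y-y)^{-m}$ for all $m\geq0$.
\end{theorem}
\begin{proof}
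Write $\tilde g(z)=g(iY-z)$. This substitution, applied to $V$ and $P$, preserves the unforced system and exchanges the two lines. Accordingly we regard $U_2,\tau_2$ as functions of $-x$. Write $U_\nu=1+\e^2\re\gamma_\nu^0$, where $\gamma_\nu^0$ has only negative frequencies. Summing the Fourier series gives $|\gamma_\nu^0|\lesssim\e^{-2}\kappa$. Let $\tau_*$ be the common mean of $\tau_1$ and $\tau_2$.

For $(X_1,X_2)\in\cK\times\cK$ let $g_\nu$ be the sum of the fields $f_k$ built from $X_\nu$. By Lemma~\ref{l:field} we can fix $Y\geq4$ such that always $|g_\nu|\leq a^2/4$ for $y\geq Y/2$. Put
\[
I=\int_{y=Y/2}(g_1+\tilde g_2)^2dx,\qquad c=\e^{-2}\im\tau_*-\tfrac12\e^2\im I,
\]
and for $\nu=1,2$ define
\[
h_\nu=ic+\tilde g_{3-\nu},\qquad \gamma_\nu=\gamma_\nu^0-\tilde g_{3-\nu}|_\R,\qquad s_\nu=I-c^2+2\e^{-4}(\tau_\nu-\tau_*)-2\e^{-2}\gamma_\nu^0 .
\]
For small $\kappa$ these data are admissible, and they depend continuously on $(X_1,X_2)$. Apply \eqref{e:map} to each $X_\nu$ with its own data. By Proposition~\ref{p:map} this is a continuous map of $\cK\times\cK$ into itself, so it has a fixed point.

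Let $f=ic+g_1+\tilde g_2$ and $Z=1+\e^2f$. Then $f=h_1+g_1$ and $\tilde f=h_2+g_2$. For $\frac32\leq y\leq Y-\frac32$ the function $f$ is holomorphic with mean $ic$. So the mean of $f^2$ is $I-c^2$ on all these lines, and \eqref{e:top} holds for both cascades. By Proposition~\ref{p:cascade}, $Z$ is a solution in the whole slab. At its two ends
\[
\re Z\wto U_\nu,\qquad H_0+Z^2\wto2\tau_\nu+\big[H_0+1+2i\e^2c+\e^4(I-c^2)-2\tau_*\big].
\]
The bracket is real by the choice of $c$, and we choose $H_0$ to make it zero. The fluxes of mass and momentum then match on both lines.
\end{proof}

\begin{corollary}
Let $W_1,W_2\in C^\infty(\T)$ have the same mean. For every sufficiently large $c$ there is a bounded unforced stationary solution in $\T\times\R$, with the regularity of Theorem~\ref{t:glue}, whose velocity is $(0,c+W_1(x))$ for $y<0$ and $(0,c+W_2(x))$ for $y>Y$.
\end{corollary}
\begin{proof}
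We may assume that the means vanish. Give the two shear flows the constant pressures $-\int W_\nu^2$, divide the velocities by $c$ and the pressures by $c^2$, and apply Theorem~\ref{t:glue}.
\end{proof}
For mean zero profiles the energy fluxes of the two shear flows differ by $\frac c2\int(W_1^2-W_2^2)+\frac12\int(W_1^3-W_2^3)$. This is the total dissipation on the two singular lines.

\section{Consequences for Onsager's conjecture}\label{s:ons}
\subsection{Flux anomaly in codimension one}
Let $x,y$ be the first two coordinates on $\T^n$ or $\R^n$, and let $S=\{y=0\}$.

\begin{theorem}\label{t:main}
Let $n\geq2$ and $b\in C^\infty(\T)$. There are a force $F\in C^\infty(\T^n)$, vanishing near $S$, and a weak solution of \eqref{e:ES} on $\T^n$, smooth off $S$, such that
\[
|\nabla^mV|+|\nabla^mP|\leq C_m\dist(\cdot,S)^{-m}\quad(m\geq0),\qquad D=b(x)\,\cH^{n-1}|_S .
\]
The field $V$ is bounded and belongs to $B^{1/p}_{p,\infty}$ for all $1<p<\infty$, in particular to $B^{1/3}_{3,\infty}$. The work of the force is $\Pi=\int_\T b$.
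\end{theorem}
\begin{proof}
A planar solution extends trivially to higher dimensions, so let $n=2$. Under $(V,P,F)\mapsto(cV,c^2P,c^2F)$ the dissipation is multiplied by $c^3$. So we may assume that $b$ is as small in $C^1$ as we like.

Let $U$ be the smooth function close to $1$ with $U^3-U=2b$. Write $U=1+\e^2(h+\re\gamma)$, where $h$ is a real constant and $\gamma$ has only negative frequencies, and set
\[
s=2\e^{-4}(U^2-1)-2\e^{-2}(h+\gamma).
\]
These data are admissible. In $0<y<\frac78$ take the solution of Proposition~\ref{p:cascade} with $H_0=1$. In $y<0$ take the shear flow $V=(0,U(x))$, $P=0$. Along the lines $y=\frac34y_k$,
\[
\re Z\wto U,\qquad \tfrac12(H+Z^2)\wto1+\e^2(h+\gamma)+\tfrac12\e^4s=U^2 .
\]
These are the fluxes of mass and momentum of the shear flow. So we have an unforced weak solution in $y<\frac78$. The energy flux is $\frac12U^3$ below $S$, while above $S$ it tends weakly to $\frac12U$. Hence $D=\frac12(U^3-U)\cH^1|_S=b\,\cH^1|_S$.

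The stream functions of the cascade and of the shear flow both have the form $x\int U$ plus a periodic function. Interpolate between them, and between the two pressures, by a smooth cutoff in $0.7\leq y\leq0.8$. The result equals the shear flow for $y\geq0.8$, so it defines a divergence-free field and a pressure on $\T^2$. They solve \eqref{e:ES} with a smooth force $F$ supported in this strip, and $D=0$ there because the solution is smooth. Integrating \eqref{e:D} gives $\Pi=\int b$.

Finally, for a small vector $v$ we use the bound on $V$ within distance $2|v|$ of $S$, and the bound on $\nabla V$ elsewhere:
\[
\|V(\cdot+v)-V\|_p^p\leq C|v|+C|v|^p\int_{|v|}^1y^{-p}dy\leq C_p|v| .\qedhere
\]
\end{proof}

\begin{corollary}\label{c:entire}
For every $n\geq2$ there is a weak solution of \eqref{e:ES} on $\R^n$ with $F=0$ which is constant for $y<0$, smooth for $y>0$, and satisfies \eqref{e:main}.
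\end{corollary}
\begin{proof}
Take $b=1$ above, so that $U$ is constant, and consider $(V,P)(2^{-j}\,\cdot)$. The bounds and the identity in \eqref{e:main} are invariant under this scaling, and on each compact set the force vanishes for large $j$. A subsequence converges boundedly, and in $C^\infty_{\rm loc}$ off $S$. This suffices to pass to the limit in \eqref{e:ES} and \eqref{e:D}.
\end{proof}

\begin{remark}
These solutions show that $B^{1/3}_{3,c_0}$ cannot be replaced by $B^{1/3}_{3,\infty}$ in the local form of the criterion of \cite{CCFS}, even for stationary planar flows. They also show that the assumption on traces in \cite{DIN} cannot be dropped. The total variation of $V$ outside the $\delta$-neighborhood of $S$ is locally $O(\log\frac1\delta)$, so they miss the class $BV\cap L^\infty$ of \cite{DI} by a logarithm.
\end{remark}

\subsection{No anomaly in higher codimension}
The vanishing of the flux for point singularities, found in \cite{LS,shv}, depends neither on homogeneity nor on the singular set being a point. The proof below uses renormalization of the Bernoulli function in the spirit of DiPerna and Lions \cite{DL}.

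\begin{theorem}\label{t:sharp}
Let $V\in B^{1/3}_{3,\infty}(\T^n)$, $P\in L^{3/2}(\T^n)$ solve \eqref{e:ES}. Suppose that $V$ and $P$ are $C^1$ outside a closed set $E$ of Hausdorff dimension less than $n-1$. Then $D=0$, and in particular $\Pi=0$.
\end{theorem}
\begin{proof}
Fix $\alpha$ with $\dim E<\alpha<n-1$, and let $\kappa>0$ be small. Cover $E$ by finitely many closed dyadic cubes $Q$ whose sides satisfy $\sum\ell(Q)^\alpha\leq\kappa$. Among all covers by dyadic cubes no smaller than the smallest of these, choose one that minimizes the sum. Then for every dyadic cube $Q'$,
\begin{equation}\label{e:pack}
\sum_{Q\subset Q'}\ell(Q)^\alpha\leq\ell(Q')^\alpha .
\end{equation}
There is a Lipschitz function $0\leq\chi_\kappa\leq1$, equal to $1$ near $E$ and supported in $\bigcup3Q$, with
\[
|\nabla\chi_\kappa|\lesssim\sum_m\nu_m,\qquad \nu_m=2^m\sum_{\ell(Q)=2^{-m}}1_{3Q}.
\]
We have $\|\nu_m\|_1\lesssim\kappa2^{-m(n-1-\alpha)}$. Let $\mathbb E_j$ denote averaging over the dyadic cubes of side $2^{-j}$. Then $\mathbb E_m\nu_m=\nu_m$, and \eqref{e:pack} gives $\mathbb E_j\nu_m\lesssim2^j$ for $0\leq j\leq m$. Hence $\|\mathbb E_j\nu_m\|_{3/2}\lesssim2^{j/3}\|\nu_m\|_1^{2/3}$. On the other hand $\|V-\mathbb E_jV\|_3\leq C2^{-j/3}$. Therefore
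\[
\begin{split}
\int|V|\nu_m&\leq\int|\mathbb E_0V|\,\nu_m+\sum_{j=1}^m\int|\mathbb E_jV-\mathbb E_{j-1}V|\,\mathbb E_j\nu_m+\int|V-\mathbb E_mV|\,\nu_m\\
&\leq C(m+1)\|\nu_m\|_1^{2/3}.
\end{split}
\]
Summing over $m$ we obtain $\int|V||\nabla\chi_\kappa|\leq C\kappa^{2/3}$.

Let $G(H)=M\arctan(H/M)$. Off $E$ we have $V\cdot\nabla H=2F\cdot V$, and so
\[
\diver(G(H)V)=2G'(H)F\cdot V .
\]
Test this with $(1-\chi_\kappa)\varphi$, where $\varphi$ is smooth, and let $\kappa\to0$. Since $G$ is bounded, the term with $\nabla\chi_\kappa$ disappears, and the identity holds on all of $\T^n$. As $HV\in L^1$, we can let $M\to\infty$ by dominated convergence. This gives $D=0$.
\end{proof}

\section{Appendix: Fourier conventions and standard estimates}
A periodic holomorphic function in a horizontal strip is written as $g=\sum\hat g(\xi)e^{i\xi z}$, $\xi\in2\pi\Z$. Multipliers act on the coefficients, that is, by convolution on each horizontal line. Trigonometric polynomials are regarded as entire functions. For a periodic sequence $c_j$ attached to the points $p_j=j\ell+iy_k$ we set $\hat c(\xi)=\ell\sum c_je^{-i\xi p_j}$, summing over one period. A multiplier acts on sequences through its values for $t=\ell\xi\in[-\pi,\pi]$. This commutes with sampling a trigonometric polynomial whose spectrum lies in $|t|<\pi$.

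\smallskip
\noindent(A1) The kernel of $P_m$ is twice a Fej\'er kernel minus another one, so its $L^1$ norm is at most $3$. By the Cauchy--Schwarz inequality and Plancherel's theorem, the kernel of a symbol $M$ on $\R$ has $L^1$ norm $\lesssim\|M\|_2^{1/2}\|M'\|_2^{1/2}$. Hence $\|Mg\|_\infty\lesssim\|g\|_\infty$ if $g$ has spectrum in a band $\lambda/16\leq|\xi|\leq\lambda$ on which $|M|+\lambda|M'|\leq1$. Likewise, a $2\pi$-periodic Lipschitz symbol $M(t)$ acts on bounded sequences with norm $\lesssim\|M\|_2+\|M\|_2^{1/2}\|M'\|_2^{1/2}$.

\smallskip
\noindent(A2) Let $g$ have spectrum in $|\xi|\leq\lambda$, and let $1\leq p\leq\infty$. Bernstein's inequality states that $\|g'\|_p\leq\lambda\|g\|_p$ on each horizontal line. By Taylor's series, the $L^p$ norms of $g$ on two lines at distance $\delta$ differ by a factor of at most $e^{\lambda\delta}$.

\smallskip
\noindent(A3) If $g$ is periodic, holomorphic and bounded by $1$ in a strip of half-width $\delta$, then on the middle line $|(1-P_m)g|\leq C_N(\lambda_m\delta)^{-N}$ for every $N\geq1$. This follows from Cauchy's estimate for $g^{(N)}$ and from (A1), applied to each $\Delta_jg$ with $j>m$.

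\smallskip
\noindent(A4) Let $g$ be holomorphic near the strip $|y-y_k|\leq\delta$, where $\delta\geq\ell$, and be either periodic or $O(|z|^{-2})$ at infinity. Poisson summation and a shift of the contour give
\[
\Big|\ell\sum_jg(p_j)-\int_{y=y_k}g\,dx\Big|\lesssim e^{-2\pi\delta/\ell}\max_\pm\int_{y=y_k\pm\delta}|g|\,dx .
\]
In the periodic case the sum and the integrals are taken over one period.

\begin{thebibliography}{99}

\bibitem{CCFS} A.~Cheskidov, P.~Constantin, S.~Friedlander, and R.~Shvydkoy, \emph{Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity 21 (2008), 1233--1252.

\bibitem{CP} A.~Cheskidov and Q.~Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.

\bibitem{ChSz} A.~Choffrut and L.~Sz\'ekelyhidi Jr., \emph{Weak solutions to the stationary incompressible Euler equations}, SIAM J. Math. Anal. 46 (2014), 4060--4074.

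\bibitem{CET} P.~Constantin, W.~E, and E.~S.~Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{DI} L.~De Rosa and M.~Inversi, \emph{Dissipation in Onsager's critical classes and energy conservation in $BV\cap L^\infty$ with and without boundary}, Comm. Math. Phys. 405 (2024).

\bibitem{DIN} L.~De Rosa, M.~Inversi, and M.~Nesi, \emph{Dissipation for codimension 1 singular structures in the incompressible Euler equations}, arXiv:2412.08493.

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{drivas} T.~D.~Drivas, \emph{Mathematical theorems on turbulence}, arXiv:2601.09619.

\bibitem{DR} J.~Duchon and R.~Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations}, Nonlinearity 13 (2000), 249--255.

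\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as, and D.~Peralta-Salas, \emph{Steady 3D Euler flows via a topology-preserving convex integration scheme}, arXiv:2501.13632.

\bibitem{eyink} G.~L.~Eyink, \emph{Energy dissipation without viscosity in ideal hydrodynamics I}, Phys. D 78 (1994), 222--240.

\bibitem{GKN} V.~Giri, H.~Kwon, and M.~Novack, \emph{The $L^3$-based strong Onsager theorem}, Ann. of Math. 204 (2026); arXiv:2305.18509.

\bibitem{GR} V.~Giri and R.-O.~Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024), 691--768.

\bibitem{isett} P.~Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018), 871--963.

\bibitem{isett-end} P.~Isett, \emph{On the endpoint regularity in Onsager's conjecture}, Anal. PDE 17 (2024), 2123--2159.

\bibitem{LWZ} Y.~Long, Y.~Wang, and C.~Zeng, \emph{Concentrated steady vorticities of the Euler equation on 2-d domains and their linear stability}, J. Differential Equations 266 (2019), 6661--6701.

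\bibitem{LS} X.~Luo and R.~Shvydkoy, \emph{2D homogeneous solutions to the Euler equation}, Comm. Partial Differential Equations 40 (2015), 1666--1687.

\bibitem{NV} M.~Novack and V.~Vicol, \emph{An intermittent Onsager theorem}, Invent. Math. 233 (2023), 223--323.

\bibitem{onsager} L.~Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento 6 (1949), Suppl. 2, 279--287.

\bibitem{shv-sing} R.~Shvydkoy, \emph{On the energy of inviscid singular flows}, J. Math. Anal. Appl. 349 (2009), 583--595.

\bibitem{shv} R.~Shvydkoy, \emph{Homogeneous solutions to the 3D Euler system}, Trans. Amer. Math. Soc. 370 (2018), 2517--2535.

\bibitem{SV} D.~Smets and J.~Van Schaftingen, \emph{Desingularization of vortices for the Euler equation}, Arch. Ration. Mech. Anal. 198 (2010), 869--925.

\end{thebibliography}

\end{document}
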